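\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\IMM}{\mathsf{IMM}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\mass}[1]{\lVert #1\rVert}

\title{A tight lower bound for general depth-$5$ circuits\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the depth-$5$ circuit complexity of iterated matrix multiplication in fixed positive characteristic. Let $\IMM_{n,d}$ be an entry of the product of $d$ generic $n\times n$ matrices. For a fixed prime $p$ and $n\ge d^{1/2+\varepsilon}$, we show that over every field of characteristic $p$, finite or infinite, the smallest $\Sigma\Pi\Sigma\Pi\Sigma$ circuit for $\IMM_{n,d}$ has size $n^{\Theta(\sqrt d)}$. The circuit need not be homogeneous, and its fan-ins and formal degree are unrestricted. The corresponding statement in characteristic zero is false. For homogeneous circuits we obtain the same bound over all fields, with a constant independent of the field.

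Kumar and Saptharishi proved a bound of $\exp(\Omega_q(\sqrt d))$ for homogeneous circuits over $\F_q$ and a polynomial in $\VNP$. Our theorem drops homogeneity and the restriction to small fields, moves the polynomial into $\VP$, and has the optimal exponent up to a constant factor.

The proof rests on two observations. In characteristic $p$, modulo the squares of the variables, a polynomial of degree $t$ with nonzero constant term factors into binomials of degree at most $pt$. And the leading monomials of the ideal generated by a suitable projection of $\IMM_{n,d}$ can be counted by a critical branching process.
\end{abstract}

\section{Introduction}

An arithmetic circuit builds a polynomial from variables and field constants using sum and product gates. The main goal of arithmetic circuit complexity is to find out how many gates explicit polynomials need. Proofs that $\VP\neq\VNP$ were announced very recently~\cite{Cla26,OAI26b}, with quasi-polynomial lower bounds (see~\cite{Raz26} for an account). They leave open the search for exponential bounds, and also the exact cost of restricting the depth for polynomials that do have small circuits. The standard test case for the second question is the iterated matrix multiplication polynomial $\IMM_{n,d}$, the $(1,1)$ entry of a product of $d$ matrices of size $n\times n$ whose entries are distinct variables.

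\subsection*{Depth reductions}

By the work of Agrawal and Vinay~\cite{AV08}, Koiran~\cite{Koi12} and Tavenas~\cite{Tav15}, a polynomial of degree $d$ with a circuit of size $s\ge d$ has a homogeneous depth-$4$ circuit of size $s^{O(\sqrt d)}$. For $\IMM_{n,d}$ the construction is simple. Cut the product into about $\sqrt d$ blocks, expand the entries of each block into monomials, and sum over the indices between the blocks. This gives size $n^{O(\sqrt d)}$ over any field.

In characteristic zero, non-homogeneous circuits do much better. Gupta, Kamath, Kayal and Saptharishi~\cite{GKKS16} reach the same size at depth $3$, and two rounds of their construction give depth-$5$ circuits of size $n^{O(d^{1/4})}$. The construction divides by factorials. It is natural to ask whether any comparable saving is possible in small characteristic.

\subsection*{Lower bounds for depth-$3$ and depth-$4$ circuits}

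Exponential lower bounds at depth $3$ were proved by Nisan and Wigderson~\cite{NW97} for homogeneous circuits. Grigoriev and Karpinski~\cite{GK98} and Grigoriev and Razborov~\cite{GR00} proved them for general circuits over a fixed finite field. At depth $4$, shifted partial derivatives~\cite{GKKS13,FLMS14} and their projected version~\cite{KLSS14,KS14} led to bounds of the form $n^{\Omega(\sqrt d)}$ for homogeneous circuits. In particular, Kumar and Saraf~\cite{KS14} proved such a bound for $\IMM_{n,d}$ over every field, with $n$ a suitable polynomial in $d$.

\subsection*{Lower bounds for depth-$5$ circuits}

Kumar and Saptharishi~\cite{KS15} showed that homogeneous depth-$5$ circuits over $\F_q$ need size $\exp(\Omega_q(\sqrt d))$ to compute a Nisan--Wigderson polynomial of degree $d$. Their proof also covers non-homogeneous circuits whose upper product gates have fan-in $O(\sqrt d)$. They asked about $\IMM$, about tightness and about larger fields. Armand, Behera and Tavenas~\cite{ABT26} relaxed the bound on the fan-in to $\mathrm{poly}(d)$. Over $\F_2$, exponential bounds with no such restriction follow from Razborov's method~\cite{Raz87}.

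Limaye, Srinivasan and Tavenas~\cite{LST21} proved super-polynomial lower bounds for general circuits of any constant depth in characteristic zero, and Forbes~\cite{For24} extended them to all fields. See also~\cite{BDS22,AGKST23}. These arguments lose a factor at least exponential in $d$. They therefore apply when $d$ is at most polylogarithmic in $n$, and give quasi-polynomial bounds. Recently, OpenAI~\cite{OAI26a} proved the tight bound $n^{\Omega(\sqrt n)}$ for homogeneous depth-$5$ circuits computing $\IMM_{n,n}$ in characteristic zero.

\paragraph{On removing homogeneity:}
A general product gate can have exponentially many factors, and these need not vanish anywhere on $\F_q^n$. The arguments of~\cite{KS15,ABT26} pay for the number of factors. The usual alternative is to homogenize the circuit, which doubles the number of product layers. In characteristic zero the upper bound $n^{O(d^{1/4})}$ shows that this loss is real. A bound of $n^{\Omega(\sqrt d)}$ must therefore use the characteristic.

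\subsection*{Our contribution}

We prove the following lower bound for unrestricted depth-$5$ circuits.

\begin{theorem}\label{thm:general}
There are absolute constants $c,C>0$ with the following property. Let $\F$ be any field of characteristic $p>0$, let $d\ge2$ and let $n\ge C\sqrt{p^3d}$. Then every depth-$5$ circuit over $\F$ that computes $\IMM_{n,d}$ has size at least
\[
\left(\frac{n}{\sqrt{p^3d}}\right)^{c\sqrt{d/p^3}}.
\]
\end{theorem}

For homogeneous circuits the characteristic plays no role.

\begin{theorem}\label{thm:hom}
There are absolute constants $c,C>0$ such that, over every field and for all $d\ge2$ and $n\ge C\sqrt d$, every homogeneous depth-$5$ circuit that computes $\IMM_{n,d}$ has size at least $(n/\sqrt d)^{c\sqrt d}$.
\end{theorem}

Both bounds match the block construction above once $n$ is polynomially larger than $\sqrt d$.

\begin{corollary}\label{cor:tight}
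Fix $\varepsilon>0$ and let $n\ge d^{1/2+\varepsilon}$. Over any field of fixed characteristic $p>0$, the smallest depth-$5$ circuit for $\IMM_{n,d}$ has size $n^{\Theta_{p,\varepsilon}(\sqrt d)}$. Over any field, the smallest homogeneous one has size $n^{\Theta_\varepsilon(\sqrt d)}$.
\end{corollary}

Thus, in fixed positive characteristic, an extra layer and unlimited formal degree together gain only a constant factor in the exponent over homogeneous depth $4$. The case $n=d$ of the second statement extends the theorem of~\cite{OAI26a} to every field, with a worse constant. We also get a bound for the determinant and the permanent.

\begin{corollary}\label{cor:det}
Over any field of characteristic $p>0$, depth-$5$ circuits for the $M\times M$ determinant or permanent have size $\exp(\Omega_p(M^{1/3}))$.
\end{corollary}

The exponent in Theorem~\ref{thm:general} has to decrease polynomially with $p$, but we do not determine the exact rate. We also do not get tight bounds for $n$ much smaller than $\sqrt d$. Section~\ref{sec:discussion} describes both gaps.

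Several ideas come from earlier work. Giving two groups of variables slightly incommensurable weights, so that polynomials of small degree cannot be balanced, is due to~\cite{LST21} and was refined in~\cite{BDS22}. Using such weights without set-multilinearization goes back to~\cite{AGKST23}. The step of letting the polynomial act as an operator on a bigraded space, which avoids the exponential loss, is from~\cite{OAI26a}. Our measure is a square-free, weighted variant of that one, and is close to the projected shifts of~\cite{KLSS14,KS14}. As in~\cite{GKKS13,KS14}, we bound it from below by counting leading monomials. The identity in Lemma~\ref{lem:binomials} is the classical formula relating moments and cumulants~\cite{Spe83}. Orzel~\cite{Orz25} used a related degeneracy of elementary symmetric polynomials in characteristic $p$ against depth-$3$ circuits of small top fan-in. What we add is the use of this identity to handle product gates at no cost in depth, and a lower bound on the measure that holds in every characteristic. All proofs of the lower bounds for $\IMM$ are given in full.

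\section{An overview of the proof}

There are three steps.
\begin{enumerate}
\item We define a measure $\Gamma(f)\in[0,1]$, the weighted density of the ideal that $f$ generates modulo the squares of the variables.
\item We show that $\Gamma(f)$ is tiny if $f$ has a small depth-$5$ circuit.
\item We find a linear projection $f$ of $\IMM_{n,d}$ for which $\Gamma(f)$ is not tiny.
\end{enumerate}

\paragraph{The complexity measure:}
Some variables are \emph{heavy} and the others are \emph{light}. Consider a random multilinear monomial that contains most heavy variables and a minority of the light ones. Then $\Gamma(f)$ is the probability that it is the leading monomial of a multiple of $f$. The probabilities are tuned to the proportion of heavy to light variables in $f$. If $f$ is divisible by a polynomial whose proportion is far from this one, then $\Gamma(f)$ is exponentially small. We call such polynomials \emph{skewed}. The goal becomes to place $f$ in an ideal generated by few skewed polynomials.

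\paragraph{Products in characteristic $p$:}
Modulo squares, a polynomial $u$ with constant term $1$ is a product of binomials $1+\kappa_S\vx^S$. The coefficient $\kappa_S$ is a sum over the partitions of $S$ into monomials of $u$, and a partition with $j$ blocks carries the factor $(j-1)!$. In characteristic $p$ only partitions with at most $p$ blocks remain. So a product of \emph{any number} of polynomials of degree $t$ with nonzero constant terms is, up to a scalar, a product of binomials of degree at most $pt$.

\paragraph{Splitting a product gate:}
We choose the proportion so that no monomial of small degree has it exactly. Each binomial then leans to the heavy side or to the light side. Collecting the two kinds writes the whole gate as $u_+u_-$, where the imbalance in each factor grows with the degree. The terms of large degree in $u_+$ and $u_-$ form two skewed polynomials, and modulo these the gate has small degree. For fixed $p$, applying this to the lower product layer leaves polynomials of degree $O(\sqrt d)$. Applying it to the upper layer leaves no term that could belong to $f$. Each gate costs two generators, whatever its fan-in.

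\paragraph{The hard polynomial:}
We take $f$ to be an entry of a product in which diagonal matrices of variables alternate with a generic matrix of rank $n$. Given a target monomial, we try to make it a leading monomial one layer at a time. The number of available choices evolves as a branching process whose population is capped at $n$. The tuning of the probabilities makes this process critical. It therefore survives $d$ generations with probability roughly $\exp(-d/n)$, which is enough when $n$ exceeds $\sqrt d$.

\section{Notation}\label{sec:notation}

\begin{itemize}
\item A depth-$5$ circuit has five layers of gates, in the order $\Sigma\Pi\Sigma\Pi\Sigma$. The bottom sum gates compute affine functions of the variables, and the other sum gates compute arbitrary linear combinations. Fan-in and fan-out are unbounded, and parallel wires are allowed. The \emph{size} is the number of gates, including the input variables. A circuit is \emph{homogeneous} if every gate computes a homogeneous polynomial.

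\item A circuit over a field is also a circuit over any extension, so we assume throughout that $\F$ is infinite.

\item We work with variables $x_{t,e}$ for $t\in[d]$ and $e\in[N]$, where $N$ is a large integer. The variables with first index $t$ form \emph{layer} $t$. We set
\[
\A=\F[\vx]/\langle x_{t,e}^2 : t\in[d],\ e\in[N]\rangle .
\]
The multilinear monomials $\vx^S$, for $S\subseteq[d]\times[N]$, form a basis of $\A$. We identify $\vx^S$ with $S$.

\item Variables are ordered by $x_{1,1}\succ\dots\succ x_{1,N}\succ x_{2,1}\succ\dots\succ x_{d,N}$. Of two monomials, the larger is the one containing the largest variable on which they differ. The \emph{leading monomial} of a nonzero element of $\A$ is its largest monomial.
\end{itemize}

\subsection*{Heavy and light variables}

Let $b\ge2$ be an integer. We shall take $b=2p$ for Theorem~\ref{thm:general} and $b=2$ for Theorem~\ref{thm:hom}. Until Section~\ref{sec:wrap} we assume that $d\ge30b^3$. Put
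\[
\tau=\left\lfloor\sqrt{\frac d{30b}}\right\rfloor,\qquad
k=\left\lfloor\frac{d-2\tau}{b+1}\right\rfloor,\qquad
m=d-k,\qquad r=m-bk,\qquad \theta=\frac rk .
\]
Then $\tau\ge b$, and $r=d-(b+1)k$ lies between $2\tau$ and $2\tau+b$. Also $k=(d-r)/(b+1)\ge(30b\tau^2-3\tau)/(b+1)\ge18\tau^2$. Hence
\begin{equation}\label{eq:params}
2\tau\le r\le3\tau,\qquad k\ge18\tau^2,\qquad 0<\theta\le\frac1{6\tau}.
\end{equation}

Layer $t$ and its variables are \emph{heavy} if $\lfloor tk/d\rfloor>\lfloor(t-1)k/d\rfloor$, and \emph{light} otherwise. There are $k$ heavy layers and $m$ light ones. A monomial $S$ with $i$ heavy and $j$ light variables has \emph{bidegree} $(i,j)$. Its \emph{mass} and its \emph{imbalance} are
\[
\mass S=bi+j,\qquad w(S)=w(i,j)=j-(b+\theta)\,i .
\]
Both are additive over disjoint unions, and $w(k,m)=0$. The algebra $\A$ is graded by bidegree. We write $g_{i,j}$ for the component of bidegree $(i,j)$ of an element $g$, and likewise for bigraded subspaces.

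\subsection*{The complexity measure}

Let $\alpha>1$ be a real parameter and put $\beta=\alpha^{1/(b+\theta)}$. Let $\pi$ be the distribution on monomials that includes each heavy variable with probability $\alpha/(1+\alpha)$ and each light variable with probability $1/(1+\beta)$, independently. A monomial of bidegree $(i,j)$ has probability
\[
\pi_{i,j}=\pi_{0,0}\,\alpha^i\beta^{-j}=\pi_{0,0}\,\beta^{-w(i,j)}.
\]

\begin{definition}[The complexity measure]
For a bihomogeneous $g\in\A$, let
\[
\Gamma(g)=\sum_{i,j}\pi_{i,j}\cdot\dim\,(g\A)_{i,j}.
\]
\end{definition}

\begin{lemma}\label{lem:basic}
Let $g,h\in\A$ be bihomogeneous.
\begin{enumerate}
\item $\Gamma(gh)\le\Gamma(g)$. If $g$ and $h$ have the same bidegree, then $\Gamma(g+h)\le\Gamma(g)+\Gamma(h)$.
\item If $g$ has bidegree $(i,j)$, then $\Gamma(g)\le\beta^{-w(i,j)}$.
\item $\Gamma(g)=\Pr_{S\sim\pi}[\,\vx^S\text{ is the leading monomial of some element of }g\A\,]$.
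\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from $gh\A\subseteq g\A$ and $(g+h)\A\subseteq g\A+h\A$. For the second, $(g\A)_{i+i',j+j'}$ is an image of $\A_{i',j'}$, so
\[
\Gamma(g)\le\sum_{i',j'}\pi_{i+i',j+j'}\dim\A_{i',j'}
=\beta^{-w(i,j)}\sum_{i',j'}\pi_{i',j'}\dim\A_{i',j'}=\beta^{-w(i,j)}.
\]
For the third, $g\A$ is bigraded. So its leading monomials of bidegree $(i,j)$ are exactly the leading monomials of $(g\A)_{i,j}$. By Gaussian elimination there are $\dim(g\A)_{i,j}$ of these.
\end{proof}

\section{Complexity measure on a depth-$5$ circuit}\label{sec:upper}

Call an element of $\A$ \emph{skewed} if all its monomials $S$ satisfy $|w(S)|\ge\tau$. All our upper bounds on $\Gamma$ come from the next lemma.

\begin{lemma}\label{lem:ideal}
Let $J$ be an ideal of $\A$ generated by $\ell$ skewed elements. If $f$ is the component of bidegree $(k,m)$ of an element of $J$, then $\Gamma(f)\le\ell d^2\beta^{-\tau}$.
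\end{lemma}

\begin{proof}
The element $f$ is a sum of at most $\ell(k+1)(m+1)\le\ell d^2$ nonzero products $g_{i,j}\,h_{k-i,m-j}$, where $g$ is one of the generators and $h\in\A$. In each product $|w(i,j)|\ge\tau$. Since $w(k,m)=0$, the two factors have opposite imbalances, so one of them has imbalance at least $\tau$. By Lemma~\ref{lem:basic} the product has measure at most $\beta^{-\tau}$. Summing over the products gives the bound.
\end{proof}

\subsection*{Polynomials factor into short binomials}

The following lemma is the only place where the characteristic is used.

\begin{lemma}\label{lem:binomials}
Let $\F$ have characteristic $p>0$, and let $u\in\A$ have a nonzero constant term. Then $u$ is a scalar times a product of binomials $1+\kappa_S\vx^S$, where $\kappa_S\in\F$ and each $S$ is a nonempty disjoint union of at most $p$ monomials of $u$.
\end{lemma}

\begin{proof}
Scale $u$ so that $u=1+\sum_{S\neq\emptyset}u_S\vx^S$. For $S\ne\emptyset$ put
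\[
\kappa_S=\sum_{j\ge1}(-1)^{j-1}(j-1)!\sum_{\{B_1,\dots,B_j\}}u_{B_1}\cdots u_{B_j},
\]
where the inner sum is over the unordered partitions of $S$ into $j$ nonempty blocks. We claim that
\begin{equation}\label{eq:cumulant}
u=\prod_{S\ne\emptyset}(1+\kappa_S\vx^S).
\end{equation}
The coefficient of each monomial on either side is an integer polynomial in the $u_S$. It is therefore enough to check the identity over $\mathbb Q$, with the $u_S$ as indeterminates. There $u-1$ is nilpotent, so logarithms and exponentials are finite sums. The coefficient of $\vx^S$ in $(u-1)^j$ is $j!$ times the inner sum above. Hence
\[
\log u=\sum_{j\ge1}\frac{(-1)^{j-1}}j(u-1)^j=\sum_{S\ne\emptyset}\kappa_S\vx^S.
\]
Since $(\vx^S)^2=0$, we have $\exp(\kappa_S\vx^S)=1+\kappa_S\vx^S$, and \eqref{eq:cumulant} follows.

In $\F$ we have $(j-1)!=0$ for $j>p$. So $\kappa_S\neq0$ only if $S$ has a partition into at most $p$ blocks, each of which is a monomial of $u$.
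\end{proof}

\subsection*{Short monomials are unbalanced}

We need the imbalance at two scales, one for each product layer. Put $\eta_1=1/3$ and $\eta_2=\tau/(bk)$.

\begin{lemma}\label{lem:imbalance}
Let $S$ be a monomial.
\begin{enumerate}
\item If $|S|\le b/2$, then $|w(S)|\ge\eta_1\mass S$.
\item If $\mass S\le3b\tau$, then $|w(S)|\ge\eta_2\mass S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(i,j)$ be the bidegree of $S$. For the first item, if $i=0$ then $w(S)=\mass S$. If $i\ge1$ then $j\le bi/2$, and so $-w(S)\ge bi-j\ge(bi+j)/3$.

For the second item, $i\le3\tau$, and so $\theta i\le1/2$ by \eqref{eq:params}. If $j=bi$, then
\[
|w(S)|=\theta i=\frac r{2bk}\mass S\ge\eta_2\mass S.
\]
Otherwise $|j-bi|\ge1$, so $|w(S)|\ge1/2$, whereas $\eta_2\mass S\le3\tau^2/k\le1/6$.
\end{proof}

\begin{definition}[Split elements]
For $\eta>0$, an element $u\in\A$ is \emph{$\eta$-split} if $u=u_+u_-$, where every monomial $S$ of $u_+$ has $w(S)\ge\eta\mass S$ and every monomial $S$ of $u_-$ has $-w(S)\ge\eta\mass S$.
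\end{definition}

Scalars are $\eta$-split. So is a binomial $1+\kappa\vx^S$ with $|w(S)|\ge\eta\mass S$. Because mass and imbalance are additive, \emph{a product of any number of $\eta$-split elements is $\eta$-split}.

\begin{lemma}[Truncation]\label{lem:truncate}
Let $u$ be $\eta$-split. There are skewed elements $g_+,g_-$ and an element $\tilde u\equiv u\pmod{\langle g_+,g_-\rangle}$ such that $\tilde u$ has the same constant term as $u$, and all monomials of $\tilde u$ have mass less than $2\tau/\eta$.
\end{lemma}

\begin{proof}
Write $u_\pm=\tilde u_\pm+g_\pm$, where $g_\pm$ consists of the terms with $|w(S)|\ge\tau$. The constant term of $u_\pm$ stays in $\tilde u_\pm$, and the monomials of $\tilde u_\pm$ have mass less than $\tau/\eta$. Take $\tilde u=\tilde u_+\tilde u_-$.
\end{proof}

For $\eta_1$ the bound on the mass is $6\tau$. For $\eta_2$ it is $2bk$, which is less than the mass $bk+m$ of a monomial of bidegree $(k,m)$.

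\subsection{Upper bound on the complexity measure}

In the next two lemmas, $f\in\F[\vx]$ is a multilinear polynomial that is bihomogeneous of bidegree $(k,m)$. We also regard it as an element of $\A$.

\begin{lemma}[General circuits]\label{lem:upper-general}
Let $\F$ have characteristic $p>0$ and let $b=2p$. If $f$ is computed by a depth-$5$ circuit with at most $s$ product gates, then $\Gamma(f)\le2sd^2\beta^{-\tau}$.
\end{lemma}

\begin{proof}
Assume $f\ne0$, and delete all gates that compute the zero polynomial. Since $\F$ is infinite, there is a point $\mathbf a$ at which no remaining gate vanishes. Substitute $\vx+\mathbf a$ for $\vx$ and read the circuit in $\A$. Now every gate has a nonzero constant term. The output is $f(\vx+\mathbf a)$. It differs from $f$ only in terms of degree less than $d$, so its component of bidegree $(k,m)$ is $f$. We build an ideal $J$ by adding two skewed generators for each product gate.

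\emph{The lower product layer.} Let $T$ be a gate in this layer. It is a product of affine functions with nonzero constant terms. By Lemma~\ref{lem:binomials}, each of these is a scalar times a product of binomials of degree at most $p=b/2$. By the first item of Lemma~\ref{lem:imbalance}, $T$ is $\eta_1$-split. Add to $J$ the two elements given by Lemma~\ref{lem:truncate}. Then $T\equiv\tilde T\pmod J$, where $\tilde T$ has the same constant term as $T$ and only monomials of mass less than $6\tau$.

\emph{The middle sum layer.} A gate $Q$ in this layer is a linear combination of gates $T$. Let $\tilde Q$ be the same combination of the $\tilde T$. Then $Q\equiv\tilde Q\pmod J$. The constant term of $\tilde Q$ is that of $Q$, so it is nonzero. All monomials of $\tilde Q$ have mass less than $6\tau$. By Lemma~\ref{lem:binomials}, $\tilde Q$ is a scalar times a product of binomials whose monomials have mass less than $6p\tau=3b\tau$. By the second item of Lemma~\ref{lem:imbalance}, $\tilde Q$ is $\eta_2$-split.

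\emph{The upper product layer.} A gate $R$ in this layer is congruent modulo $J$ to a product of elements $\tilde Q$, and this product is $\eta_2$-split. Add to $J$ the two elements given by Lemma~\ref{lem:truncate}. Then $R$ is congruent to an element whose monomials all have mass less than $2bk$.

Summing at the output gate, we get $f(\vx+\mathbf a)-h\in J$ for some $h$ with $h_{k,m}=0$. So $f$ is the component of bidegree $(k,m)$ of an element of $J$. The ideal has at most $2s$ generators, and Lemma~\ref{lem:ideal} applies.
\end{proof}

For homogeneous circuits we can afford to expand products directly.

\begin{lemma}[Homogeneous circuits]\label{lem:upper-hom}
Let $\F$ have any characteristic and let $b=2$. If $f$ is computed by a homogeneous depth-$5$ circuit with at most $s$ product gates, then $\Gamma(f)\le2^{136\tau}sd^2\beta^{-\tau}$.
\end{lemma}

\begin{proof}
Delete the gates that compute zero. At each middle or top sum gate, drop the inputs whose degree differs from that of the gate, since they cancel. Each lower product gate is now a scalar times a product of linear forms, and each upper product gate feeding the output has degree $d$. Again we build an ideal $J$ with skewed generators.

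Let $T$ be a lower product gate of degree at least $2\tau$. Choose $2\tau$ of its linear factors, write each as its heavy part plus its light part, and expand. Each of the $4^\tau$ terms is divisible by a product of $\tau$ heavy linear forms or by a product of $\tau$ light ones. Both kinds of product are skewed. So adding at most $4^\tau$ generators puts $T$ in $J$. After doing this for all such $T$, the ideal contains every middle gate of degree at least $2\tau$, and every upper product gate with such an input.

Let $R$ be any other upper product gate of degree $d$. Its factors have degree less than $2\tau$. Go through them in order, closing a group as soon as its degree exceeds $\tau$. This writes $R$ as a product of at most $d/\tau+1$ polynomials $H$, each of degree at most $3\tau$. The monomials of $H$ have mass at most $3b\tau$. By the second item of Lemma~\ref{lem:imbalance}, $H=H_++H_-$, where the monomials of $H_\pm$ satisfy $\pm w(S)\ge\eta_2\mass S$. Expanding the product writes $R$ as a sum of at most $2^{d/\tau+1}$ elements that are $\eta_2$-split. By Lemma~\ref{lem:truncate}, after adding at most $2^{d/\tau+2}$ generators, $R$ is congruent to an element with no component of bidegree $(k,m)$.

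Since $\tau\ge2$, we have $d<60(\tau+1)^2\le135\tau^2$. So each product gate contributes at most $2^{136\tau}$ generators, and Lemma~\ref{lem:ideal} finishes the proof.
\end{proof}

\section{Lower bound for the complexity measure for a projection of $\IMM$}\label{sec:lower}

Let $N\ge n$. Choose an $N\times n$ matrix $U$ and an $n\times N$ matrix $V$ over $\F$ such that every minor of $G=UV$ of order at most $n$ is nonzero. Such a choice exists. Indeed, each of these minors is a nonzero polynomial in the entries of $U$ and $V$, as one sees by taking the relevant rows of $U$ and columns of $V$ to be unit vectors, and $\F$ is infinite. Let $D_t$ be the diagonal matrix with entries $x_{t,1},\dots,x_{t,N}$, and define
\begin{equation}\label{eq:f}
f=\bigl(G\,D_d\,G\,D_{d-1}\cdots G\,D_1\,G\bigr)_{1,1}.
\end{equation}
Every monomial of $f$ has one variable from each layer. So $f$ is multilinear and has bidegree $(k,m)$.

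\begin{lemma}\label{lem:projection}
The polynomial $f$ is obtained from $\IMM_{n,d}$ by substituting linear forms for the variables.
\end{lemma}

\begin{proof}
Each $Y_t=VD_tU$ is an $n\times n$ matrix of linear forms, and $f=(UY_d\cdots Y_1V)_{1,1}$. Substitute the first row of $UY_d$ for the first row of the first matrix, and the first column of $Y_1V$ for the first column of the last matrix. Substitute $Y_{d-1},\dots,Y_2$ for the matrices in between.
\end{proof}

\subsection{Leading monomials of $f\A$}

Write a monomial as $S=(S_1,\dots,S_d)$, where $S_t\subseteq[N]$ records its variables in layer $t$. A \emph{gap} of $S_t$ is an element of $[N]\setminus S_t$. Define sets $E_0,\dots,E_d\subseteq[N]$ as follows. Put $E_0=\{1\}$. For $t\ge1$, consider the elements $e\in S_t$ such that fewer than $|E_{t-1}|$ gaps of $S_t$ are smaller than $e$. Let $E_t$ consist of these elements, or of the first $n$ of them if there are more than $n$.

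\begin{lemma}\label{lem:leading}
If $E_d\neq\emptyset$, then $\vx^S$ is the leading monomial of an element of $f\A$.
\end{lemma}

\begin{proof}
Let $\mathbf 1_e\in\F^N$ be the $e$-th unit vector. Define vectors in $\A^N$ by $F_0=\mathbf 1_1$ and $F_t=D_tGF_{t-1}$, so that $f=(GF_d)_1$. We view them as polynomials with coefficients in $\F^N$. Let $S_{\le t}$ be the part of $S$ in the first $t$ layers. We prove by induction on $t$ that for each $e\in E_t$ there is a $g\in\A$, involving only the first $t$ layers, such that
\begin{equation}\label{eq:induction}
gF_t=\vx^{S_{\le t}}\,\mathbf 1_e+\text{terms with smaller monomials}.
\end{equation}
For $t=0$ take $g=1$.

Let $t\ge1$ and $e\in E_t$. Let $e_1,\dots,e_{h-1}$ be the gaps of $S_t$ that are smaller than $e$. Then $h\le|E_{t-1}|\le n$. The submatrix of $G$ with rows $e_1,\dots,e_{h-1},e$ and any $h$ columns from $E_{t-1}$ is invertible. So there is a vector $v\in\F^N$, supported on $E_{t-1}$, with
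\[
(Gv)_{e_1}=\dots=(Gv)_{e_{h-1}}=0\qquad\text{and}\qquad(Gv)_e=1.
\]
By the induction hypothesis and linearity, there is a $g'$ in the first $t-1$ layers such that $g'F_{t-1}$ equals $\vx^{S_{\le t-1}}v$ plus terms with smaller monomials. Let $y$ be the product of the variables $x_{t,e'}$ with $e'\in S_t\setminus\{e\}$, and put $g=yg'$. Then $gF_t=yD_tG\,(g'F_{t-1})$.

The smaller terms of $g'F_{t-1}$ contribute only monomials smaller than $\vx^{S_{\le t}}$, because earlier layers take precedence in the order. The remaining contribution is
\[
\vx^{S_{\le t-1}}\sum_{e'\in[N]}(Gv)_{e'}\;y\,x_{t,e'}\,\mathbf 1_{e'}.
\]
Every term with $e'<e$ vanishes. Either $e'\in S_t$, and then $y\,x_{t,e'}=0$ in $\A$, or $e'$ is a gap, and then $(Gv)_{e'}=0$. The term with $e'=e$ is $\vx^{S_{\le t}}\mathbf 1_e$. A nonzero term with $e'>e$ has $x_{t,e'}$ in place of $x_{t,e}$, so its monomial is smaller. This proves \eqref{eq:induction}.

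Finally take $e\in E_d$ and the corresponding $g$. Then $gf$ equals $G_{1,e}\vx^S$ plus smaller terms, and $G_{1,e}\neq0$.
\end{proof}

\subsection{A critical branching process}

Put $\mu_t=\alpha$ if layer $t$ is heavy and $\mu_t=1/\beta$ if it is light. Under $\pi$, each element of $[N]$ lies in $S_t$ with probability $\mu_t/(1+\mu_t)$. In an infinite sequence of such trials, the numbers of elements before the first gap and between consecutive gaps are independent geometric random variables. Each has mean $\mu_t$ and variance $\mu_t(1+\mu_t)$. This leads to the process
\[
Z_0=1,\qquad Z_t=\min\bigl(n,\ \xi_{t,1}+\dots+\xi_{t,Z_{t-1}}\bigr),
\]
where the $\xi_{t,i}$ are independent and geometric on $\{0,1,2,\dots\}$ with mean $\mu_t$.

\begin{lemma}\label{lem:survival}
If $n\ge4\alpha^5$, then $\Pr[Z_d\ge1]\ge\frac1n\exp(-4\alpha^5d/n)$.
\end{lemma}

\begin{proof}
Let $M_t=\mu_1\cdots\mu_t$, with $M_0=1$. Exactly $i=\lfloor tk/d\rfloor$ of the first $t$ layers are heavy. Hence $M_t=\beta^{-w(i,t-i)}$, and $w(i,t-i)=t-(d/k)i$ lies in $[0,d/k)$. Since $\beta^{d/k}=\alpha\beta\le\alpha^2$, we get
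\[
\alpha^{-2}\le M_t\le1 .
\]
We follow the normalized population $Z_t/M_t$ through the function
\[
\psi(y)=\begin{cases}y-y^2/(2n)&\text{if }0\le y\le n,\\ n/2&\text{if }y\ge n.\end{cases}
\]
The derivative of $\psi$ is $(1/n)$-Lipschitz, so for all $y,y'\ge0$,
\begin{equation}\label{eq:taylor}
\psi(y')\ge\psi(y)+\psi'(y)(y'-y)-\frac{(y'-y)^2}{2n}.
\end{equation}

Condition on $Z_{t-1}=z$. Put $y=z/M_{t-1}$ and $Y=(\xi_{t,1}+\dots+\xi_{t,z})/M_t$. Then $Y$ has mean $y$, and its variance is
\[
\frac{z\mu_t(1+\mu_t)}{M_t^2}=\frac{y(1+\mu_t)}{M_t}\le2\alpha^3y .
\]
The cap at $n$ does not change the value of $\psi$, because $n/M_t\ge n$. So $\psi(Z_t/M_t)=\psi(Y)$. Also $y\le\alpha^2n$, which gives $\psi(y)\ge\min(y,n)/2\ge y/(2\alpha^2)$. Taking expectations in \eqref{eq:taylor}, we obtain
\[
\E\bigl[\psi(Z_t/M_t)\bigm|Z_{t-1}=z\bigr]\ge\psi(y)-\frac{\alpha^3y}n\ge\Bigl(1-\frac{2\alpha^5}n\Bigr)\psi(y).
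\]
Since $\psi(1)\ge1/2$ and $2\alpha^5/n\le1/2$, iterating gives
\[
\E[\psi(Z_d/M_d)]\ge\tfrac12\Bigl(1-\frac{2\alpha^5}n\Bigr)^d\ge\tfrac12\exp(-4\alpha^5d/n).
\]
As $\psi(0)=0$ and $\psi\le n/2$, the left side is at most $\frac n2\Pr[Z_d\ge1]$.
\end{proof}

\subsection*{Putting them together}

\begin{lemma}\label{lem:lower}
Suppose that $n\ge4\alpha^5$. For all sufficiently large $N$, the polynomial $f$ of \eqref{eq:f} satisfies
\[
\Gamma(f)\ge\frac1{2n}\exp(-4\alpha^5d/n).
\]
\end{lemma}

\begin{proof}
Draw $S\sim\pi$, and extend each $S_t$ by further independent trials to a random set of positive integers. Let $\xi_{t,i}$ be the number of its elements after the $(i-1)$-th gap and before the $i$-th. These variables define the process $Z_t$. If every $S_t$ has at least $n$ gaps within $[N]$, then $|E_t|=Z_t$ for all $t$. The probability of this event tends to $1$ as $N\to\infty$ with the other parameters fixed. By the third item of Lemma~\ref{lem:basic} and by Lemma~\ref{lem:leading},
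\[
\Gamma(f)\ge\Pr[E_d\ne\emptyset]\ge\Pr[Z_d\ge1]-o_{N\to\infty}(1).
\]
Now apply Lemma~\ref{lem:survival}.
\end{proof}

\section{Wrapping up the proof}\label{sec:wrap}

\begin{theorem}\label{thm:combined}
There is an absolute constant $\rho_0$ with the following property. Let $d\ge2$, and suppose that $\IMM_{n,d}$ is computed by a depth-$5$ circuit of size $s$. Assume either that the field has characteristic $p>0$ and $b=2p$, or that the circuit is homogeneous and $b=2$. Put
\[
L=\sqrt{d/b^3}\qquad\text{and}\qquad\rho=n/\sqrt{b^3d}.
\]
If $\rho\ge\rho_0$, then $s\ge\rho^{L/3080}$.
\end{theorem}

\begin{proof}
We take $\rho_0\ge16$. The polynomial depends on at least $n$ variables, so $s\ge n\ge\rho$. If $d<30b^3$, then $L<6$ and there is nothing more to prove. Otherwise, use the parameters of Section~\ref{sec:notation} with $\alpha=\rho^{1/10}$. Then
\[
4\alpha^5=4\sqrt\rho\le n\qquad\text{and}\qquad\frac{4\alpha^5d}n=\frac{4L}{\sqrt\rho}\le L .
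\]
By Lemma~\ref{lem:lower}, for large $N$ the polynomial $f$ of \eqref{eq:f} has $\Gamma(f)\ge e^{-L}/(2n)$.

By Lemma~\ref{lem:projection}, $f$ has a depth-$5$ circuit with at most $s$ product gates. This circuit is homogeneous if the original one is. We have $\tau\ge\frac12\sqrt{d/(30b)}\ge bL/11$ and $\beta\ge\alpha^{1/(2b)}$, so
\[
\beta^\tau\ge\alpha^{L/22}=\rho^{L/220}.
\]
When $b=2$ we also have $\tau\le L$. In either case, Lemma~\ref{lem:upper-general} or Lemma~\ref{lem:upper-hom} gives
\[
\Gamma(f)\le2\cdot2^{136L}\,sd^2\rho^{-L/220}.
\]
Comparing the two bounds on $\Gamma(f)$ yields
\[
4nd^2s\ge\bigl(2^{-138}\rho^{1/220}\bigr)^L\ge\rho^{L/440},
\]
provided $\rho_0$ is large enough. Since $d\le n^2$ and $4\le n\le s$, the left side is at most $s^7$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:general} and~\ref{thm:hom}]
Apply Theorem~\ref{thm:combined} with $b=2p$. Then $L=\sqrt{d/p^3}/\sqrt8$ and $\rho=n/\sqrt{8p^3d}$. If $C$ is large, then $\rho\ge\rho_0$ and $\rho\ge(n/\sqrt{p^3d})^{1/2}$. This gives Theorem~\ref{thm:general}. The same calculation with $b=2$ gives Theorem~\ref{thm:hom}.
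\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
If $n\ge d^{1/2+\varepsilon}$, then $n/\sqrt d\ge n^{2\varepsilon/(1+2\varepsilon)}$. So for large $n$ the two theorems give the lower bounds. Only finitely many pairs $(n,d)$ remain, and they are absorbed in the constants. The upper bound is the block construction from the introduction, which is homogeneous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
The polynomial $\IMM_{n,d}$ has an algebraic branching program with $O(nd)$ vertices. By Valiant's construction~\cite{Val79}, it is obtained from the determinant, and also from the permanent, of order $O(nd)$ by substituting variables and constants. Choose $n=\lceil2C\sqrt{p^3d}\,\rceil$, and take $d$ as large as the order $M$ permits. Then $d=\Theta_p(M^{2/3})$, and Theorem~\ref{thm:general} gives size at least $2^{c\sqrt{d/p^3}}$.
\end{proof}

\section{Discussion}\label{sec:discussion}

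\subsection{The dependence on the characteristic}

The exponent in Theorem~\ref{thm:general} cannot be made independent of $p$. The following variant of the construction of~\cite{GKKS16} shows this. It needs only one of its two fan-ins to be smaller than the characteristic.

\begin{proposition}\label{prop:upper}
Let $\F$ be algebraically closed and let $n\ge2$. If $\F$ has characteristic $p>0$, then $\IMM_{n,d}$ has depth-$5$ circuits of size $n^{O(\sqrt d/p+d^{1/4})}$. In characteristic zero it has depth-$5$ circuits of size $n^{O(d^{1/4})}$.
\end{proposition}

\begin{proof}
Let $a$ and $h$ be positive integers with $h!\neq0$ in $\F$. We first show that an entry of a product of $ah$ matrices has a $\Sigma\Pi\Sigma$ circuit of size $n^{O(a+h)}$. Such an entry is a sum of $n^{a-1}$ products $P_1\cdots P_a$, where each $P_j$ is a sum of $n^{h-1}$ monomials of degree $h$. By the identity
\[
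h!\,y_1\cdots y_h=\sum_{I\subseteq[h]}(-1)^{h-|I|}\Bigl(\sum_{i\in I}y_i\Bigr)^h,
\]
we can write $P_j=\sum_{i=1}^H\ell_{j,i}^h$ with linear forms $\ell_{j,i}$ and $H\le(2n)^h$. By inclusion--exclusion,
\[
P_1\cdots P_a=\sum_{I\subseteq[a]}(-1)^{a-|I|}\;[z^a]\prod_{j\in I}\prod_{i=1}^H\bigl(1+z\,\ell_{j,i}^h\bigr),
\]
where $[z^a]$ extracts the coefficient of $z^a$. This coefficient is a linear combination of the values of the product at $aH+1$ points $z\in\F$. At each such point, $1+z\ell_{j,i}^h$ is a product of affine functions. This gives the $\Sigma\Pi\Sigma$ circuit.

Now suppose that $(ah)^2\ge d$, and pad the product with identity matrices to length $(ah)^2$. Apply the construction within blocks of length $ah$, and then to the product of the blocks. Merging the two adjacent sum layers gives a depth-$5$ circuit of size $n^{O(a+h)}$. In characteristic $p$ take $h=\min(p-1,\lceil d^{1/4}\rceil)$, and in characteristic zero take $h=\lceil d^{1/4}\rceil$. In both cases take $a=\lceil\sqrt d/h\rceil$.
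\end{proof}

So for $p\le d^{1/4}$ and $n\ge d$, over an algebraically closed field, the exponent of $n$ lies between $\Omega(\sqrt d/p^{3/2})$ and $O(\sqrt d/p)$. We have not closed this gap of $\sqrt p$. The loss occurs in Lemma~\ref{lem:imbalance}. Its first item forces a light variable to weigh about $1/p$ as much as a heavy one, and this limits the imbalance available in the second item.

\subsection{Narrow matrices}

The upper bound $n^{O(\sqrt d)}$ holds for every $n\ge2$, while our lower bound needs $n$ to exceed a constant multiple of $\sqrt d$. The reason is the factor $\exp(-4\alpha^5d/n)$ in Lemma~\ref{lem:survival}, which has to be smaller in scale than the saving $\beta^{\tau}$. For smaller $n$ and fixed $p$, shortening the product to length $\Theta_p(n^2)$ gives a bound of $\exp(\Omega_p(n))$. We do not know whether $\IMM_{n,d}$ needs depth-$5$ circuits of size $\exp(\Omega_p(\sqrt d))$ when $n$ is constant. A positive answer would raise the exponent $1/3$ in Corollary~\ref{cor:det} to $1/2$.

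\subsection{General circuits in characteristic zero}

Lemma~\ref{lem:binomials} has no analogue in characteristic zero, and Proposition~\ref{prop:upper} shows that the right exponent there is at most of order $d^{1/4}$. Our methods do not decide whether $n^{\Omega(d^{1/4})}$ gates are necessary when $n$ and $d$ are polynomially related.

\end{document}
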